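\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\fin}{f^{\mathrm{in}}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

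\begin{document}

\title[An infinite cascade of soft photons]{Scattering theory for
infrared regular spin-boson models: An infinite cascade of soft photons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an atom with finitely many levels coupled to a massless Bose
field. We construct form factors, smooth away from the origin and square
integrable against any prescribed infrared weight, for which a ground
state and the asymptotic fields exist but asymptotic completeness fails,
however small the coupling constant is. The atom emits infinitely many
soft photons, in a state which is neither Fock nor coherent. The mean
photon number diverges and, for one value of the coupling constant, we
show that the scattering operator is not unitary.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the scattering of massless scalar bosons,
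which we call photons, by a confined quantum system, which we call the
atom. The coupling is linear in the field and is described by a form
factor $v(k)$. Asymptotic completeness is the statement that every state
evolves into bound states of the coupled system accompanied by free
photons, the number of which is finite with probability one.

For massive bosons the energy controls the number of particles, and
completeness is a theorem \cite{DG99,FGS02}. For photons a finite amount
of energy can be shared among infinitely many quanta. The usual way of
excluding an infrared catastrophe is to require
\begin{equation}\label{eq:IR}
 \int (1+|k|^{-2})\,|v(k)|^2\,\d k<\infty\ .
\end{equation}
Under this condition there is a ground state \cite{Ge00}. If $v$ is also
smooth away from the origin, the asymptotic fields and the wave operators
exist. The conjecture of asymptotic completeness for massless Pauli--Fierz
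Hamiltonians, in its general form, is that the wave operators are then
unitary. In particular the asymptotic fields should be of Fock type. We
refer to Derezi\'nski and G\'erard \cite{DG04} and to \cite{De09,Ge02} for
the conjectures and open problems concerning these operators. The non-Fock
sectors constructed in \cite{DG04} are coherent, and they appear when
\eqref{eq:IR} is violated.

We show that the conjecture is false in this generality. For every atom
with a simple ground state and a non-trivial coupling, there is a form
factor $v$, smooth away from the origin and satisfying \eqref{eq:IR} with
$|k|^{-2}$ replaced by any weight given in advance, for which infinitely
many photons are emitted. The same $v$ works for all coupling constants in
$(0,1]$. The outgoing cloud has exactly one photon in each of infinitely
many modes, so it is orthogonal to every coherent sector. For coupling
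constant $1$, a single incoming photon produces such a cloud with a
probability as close to one as we wish.

The strongest positive results that we know of concern small coupling. For
spin-boson models, De Roeck and Kupiainen \cite{DK13} bounded the photon
number uniformly in time. Completeness was then proved by Faupin and Sigal
\cite{FS14} and by De Roeck, Griesemer and Kupiainen \cite{DGK15}. These
works assume decay of the correlation function of the field, or pointwise
bounds on $v$ and its derivatives as $k\to0$. Our theorem shows that no
weighted $L^2$ condition on $v$ can replace such assumptions. It does not
decide the problem at large coupling for form factors which satisfy them.

For a perturbed harmonic oscillator see \cite{Sp97}. A different
obstruction is known in the Friedrichs model, where a rough form factor
can create singular spectrum \cite{PP70}. That is a one-particle effect,
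and it involves no production of photons.

The mechanism is as follows. The form factor has thin peaks at frequencies
tending to zero. Photons in one peak stay coupled to the atom for a long
time. Since the response of the atom is not linear, they are converted
into photons of the next peak, and the energy difference is radiated. This
step is repeated forever.

The sequence of infrared cutoffs with spectral gaps that we use goes back
to \cite{Pi03} and \cite{BFP06}. Each step is a weak coupling limit in the
spirit of \cite{Da74} and \cite{DDR08}. The parameters are chosen so that
later steps do not disturb earlier ones, as for the sparse potentials of
\cite{Pe78}. That two equal decay rates allow an almost complete
conversion of one photon is known in quantum optics \cite{Ko09}.

Section~\ref{sec:model} introduces the Hamiltonian and its asymptotic
fields. Section~\ref{sec:main} contains the main theorem and the three
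statements on which it rests. The proofs occupy
sections~\ref{sec:weak}--\ref{sec:final} and the appendix.

\section{The model}\label{sec:model}

Let $\cK$ be a finite dimensional Hilbert space. Let $K\geq0$ and $G$ be
self-adjoint operators in $\cK$, with $\|G\|\leq1$. We write $\gF(\gh)$
for the bosonic Fock space over $\gh$, and we set
\[
 \cH=\cK\otimes\gF(L^2(\R^3)),\qquad \omega(k)=|k|,\qquad
 \cD=C_0^\infty(\R^3\setminus\{0\})\ .
\]
Scalar products are antilinear in the first variable. The number operator
is $N$, and $\phi(f)=a(f)+a^*(f)$. If $\gh$ is a closed subspace of
$L^2(\R^3)$, we regard $\cK\otimes\gF(\gh)$ as a subspace of $\cH$.

We recall the bounds
\begin{equation}\label{eq:Nbound}
\begin{split}
 \|\phi(v)\Psi\|&\leq 2\|v\|\,\|(N+1)^{1/2}\Psi\|\ ,\\
 \|\phi(v)\Psi\|&\leq 2\|(1+\omega^{-1/2})v\|\,
 \|(\d\Gamma(\omega)+1)^{1/2}\Psi\|\ .
\end{split}
\end{equation}
For $v$ satisfying \eqref{eq:IR}, the Hamiltonian
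\begin{equation}\label{eq:H}
 H(v)=K+\d\Gamma(\omega)+G\,\phi(v)
\end{equation}
is thus self-adjoint on the domain of $\d\Gamma(\omega)$ and bounded from
below. If $v$ vanishes for $|k|<\sigma$, we denote by $H^\sigma(v)$ its
restriction to $\cK\otimes\gF(L^2(\{|k|\geq\sigma\}))$.

We start from a form factor $v_0\in\cD$, possibly zero, which vanishes for
$|k|<\sigma_*$, where $\sigma_*>0$. Let
\[
 \cE(h)=\inf\spec\big(H^{\sigma_*}(v_0)+hG\big),\qquad h\in\R\ .
\]

\begin{hypothesis}\label{hyp}
$(i)$ $\cE(0)$ is a simple isolated eigenvalue of $H^{\sigma_*}(v_0)$.

\noindent$(ii)$ There is an integer $r\geq3$ such that
$\cE^{(r)}(0)\neq0$.
\end{hypothesis}

By $(i)$, $\cE$ is analytic near $0$. Condition $(ii)$ says that the
response to a static field is not linear.

\begin{proposition}\label{prop:hyp}
Hypothesis~\ref{hyp} holds in each of the following cases.

\noindent$(a)$ $v_0=0$, the lowest eigenvalue of $K$ is simple, and its
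eigenvector is not an eigenvector of $G$.

\noindent$(b)$ $v_0\in\cD$ is arbitrary, $\cK=\C^2$,
$K=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and
$G=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. This is the
usual spin-boson model.
\end{proposition}

\begin{proof}
In case $(a)$, $(i)$ is clear, $\cE(h)$ is the lowest eigenvalue of
$K+hG$, and second order perturbation theory gives $\cE''(0)<0$. Suppose
that $\cE$ coincides near $0$ with a polynomial $p$. Then
$\det(K+hG-p(h))=0$ for all $h$, so $|p(h)|\leq\|K\|+|h|$. Hence $p$ is
affine, which is a contradiction.

In case $(b)$, $\cE(h)$ is a discrete eigenvalue for every $h$, because
the photon energies are bounded away from zero \cite{DG99}. After a
multiplication by a phase in $L^2(\R^3)$ we may suppose that $v_0$ is
real. We use the Schr\"odinger representation of the Fock space, and a
basis of eigenvectors of $G$ in which the off-diagonal entries of $K$ are
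negative. Then $\e^{-t(K+\d\Gamma(\omega))}$ improves positivity and
$G(h+\phi(v_0))$ is a multiplication operator. By the Perron--Frobenius
argument \cite[section~XIII.12]{RS4}, $\cE(h)$ is simple. Thus $\cE$ is
real analytic on $\R$. The function $\cE(h)+|h|$ is bounded, as is seen by
testing on eigenvectors of $G$ without photons. Hence $\cE$ is not a
polynomial.
\end{proof}

We now define the asymptotic fields (see \cite{DG04}). Let $H=H(v)$, where
$v$ satisfies \eqref{eq:IR} and is smooth away from the origin. For
$f\in\cD$ the integrals
\begin{equation}\label{eq:cook}
 I_\pm(f,v)=\int_{\pm s>0}|\la \e^{-is\omega}f,v\ra|\,\d s
\end{equation}
are finite, by two integrations by parts in $|k|$. We have
\begin{equation}\label{eq:at}
 \e^{itH}a(\e^{-it\omega}f)\e^{-itH}
 =a(f)-i\int_0^t\la\e^{-is\omega}f,v\ra\,\e^{isH}G\e^{-isH}\,\d s\ .
\end{equation}
This holds on the domain of $H$, which is a core for both sides. The
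operators $a_\pm(f)$ are defined by setting $t=\pm\infty$ on the right
hand side. They satisfy
\begin{equation}\label{eq:apm}
 \|a_\pm(f)-a(f)\|\leq I_\pm(f,v),\qquad
 \e^{itH}a_\pm(f)\e^{-itH}=a_\pm(\e^{it\omega}f)\ .
\end{equation}
The associated Weyl operators $\e^{i\phi_\pm(f)}$ form two regular
representations of the canonical commutation relations. By the
Stone--von Neumann theorem, any orthonormal vectors $f_1,\dots,f_n\in\cD$
give a factorization
\begin{equation}\label{eq:SvN}
 \cH\simeq\gF(\C)^{\otimes n}\otimes\cH'
\end{equation}
in which $a_+(f_j)$ is the annihilation operator of the $j$-th factor.

The operators $a_\pm(f)$ annihilate the eigenvectors of $H$. The wave
operators $W_\pm:\cH_{\rm pp}(H)\otimes\gF(L^2(\R^3))\to\cH$ are the
isometries given by
\[
 W_\pm\big(\Phi\otimes\e^{i\phi(f)}\Omega_{\rm vac}\big)
 =\e^{i\phi_\pm(f)}\Phi\ ,
\]
where $\Omega_{\rm vac}$ is the Fock vacuum. The scattering operator is
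$S=W_+^*W_-$. Asymptotic completeness means that $\Ran W_\pm=\cH$.

Let $\cH^+_{\rm coh}$ be the closed span of the joint eigenvectors of the
operators $a_+(f)$, $f\in\cD$. The Weyl operators map joint eigenvectors
to joint eigenvectors. Thus $\cH^+_{\rm coh}$ contains the Fock sector and
all the coherent sectors of the outgoing representation. In particular it
contains $\Ran W_+$.

For a unit vector $f\in\cD$, let $P_j(f)$ be the spectral projection of
$a_+^*(f)a_+(f)$ for the eigenvalue $j$. For an orthonormal sequence
$\mathbf f=(f_n)_{n\geq1}$ in $\cD$ we set
\[
 Q(\mathbf f)=\operatorname*{s-lim}_{n\to\infty}P_1(f_1)\cdots P_1(f_n)\ .
\]
This is the projection onto the states with exactly one outgoing photon in
each of the modes $f_n$.

\begin{proposition}\label{prop:Q}
The projection $Q(\mathbf f)$ vanishes on $\cH^+_{\rm coh}$. If
$Q(\mathbf f)\Psi\neq0$, then
\begin{equation}\label{eq:Ndiv}
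 \lim_{t\to+\infty}\|N^{1/2}\e^{-itH}\Psi\|=\infty\ ,
\end{equation}
where the norm is infinite for vectors outside the domain of $N^{1/2}$.
\end{proposition}

\begin{proof}
Suppose that $a_+(f_j)\Psi=z_j\Psi$ for all $j$. In \eqref{eq:SvN}, $\Psi$
is a product of coherent vectors and of a vector of $\cH'$. Therefore
\[
 \|P_1(f_1)\cdots P_1(f_n)\Psi\|^2
 =\|\Psi\|^2\prod_{j=1}^n|z_j|^2\e^{-|z_j|^2}\leq\e^{-n}\|\Psi\|^2\ .
\]
This gives the first statement. Next,
$N\geq\sum_{j\leq n}a^*(\e^{-it\omega}f_j)a(\e^{-it\omega}f_j)$ as
quadratic forms. By \eqref{eq:at} we get, for every $\Psi$ and every $n$,
\[
 \liminf_{t\to+\infty}\|N^{1/2}\e^{-itH}\Psi\|^2
 \geq\sum_{j=1}^n\|a_+(f_j)\Psi\|^2\geq n\,\|Q(\mathbf f)\Psi\|^2\ .
 \qedhere
\]
\end{proof}

\section{Main results}\label{sec:main}

We fix $\Lambda>0$, $0<\ve<1$ and a continuous function $\rho$ on
$(0,\infty)$ with $\rho(x)\geq1+x^{-2}$. It may grow arbitrarily fast as
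$x\to0$.

\begin{theorem}\label{thm:main}
Suppose that Hypothesis~\ref{hyp} holds. There is a radial function
$u\in C^\infty(\R^3\setminus\{0\})$, positive for $0<|k|<\Lambda$ and zero
for $|k|\geq\Lambda$, with
\begin{equation}\label{eq:weight}
 \int\rho(|k|)\,u(k)^2\,\d k\leq\ve^2\ ,
\end{equation}
such that the operators $H_g=H(v_0+gu)$, $0<g\leq1$, have a normalized
ground state $\Omega_g$, with energy $E_g$, and have the following
properties.

\noindent$(i)$ Failure of asymptotic completeness.

For every $g\in(0,1]$ there is an orthonormal sequence $\mathbf f$ in
$\cD$ with $Q(\mathbf f)\neq0$. Thus $\cH^+_{\rm coh}\neq\cH$, and the
outgoing fields are not of Fock type. For no $\delta>0$ is the spectral
subspace of $H_g$ for $[E_g,E_g+\delta]$ contained in $\Ran W_+$.

\noindent$(ii)$ Divergence of the photon number.

For every $g\in(0,1]$, \eqref{eq:Ndiv} holds for all $\Psi$ outside a
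proper closed subspace of $\cH$.

\noindent$(iii)$ Failure of unitarity.

For $g=1$ one can choose $\mathbf f$ and a unit vector $\fin\in\cD$ such
that
\[
 \|(1-Q(\mathbf f))\,a_-^*(\fin)\Omega_1\|\leq\ve\ .
\]
In particular $\|S(\Omega_1\otimes\fin)\|\leq\ve$.
\end{theorem}

\begin{remark}
Take $v_0=0$ and $\Lambda>\|K\|$. The form factor is then positive at all
the transition frequencies of the atom, and the coupling is as weak as we
please. In case $(b)$ of Proposition~\ref{prop:hyp} we may instead take
$v_0$ arbitrary and $\Lambda$ small, so that $v_0$ is only modified near
the origin. No pointwise bound on $u$ near the origin is claimed.
\end{remark}

The proof uses Hamiltonians with infrared cutoffs, which we now introduce.
Fix an irrational number $\gamma\in(0,1/(8r))$. For $\sigma_0>0$ and
$n\geq0$ we set
\[
 \sigma_n=\gamma^n\sigma_0,\qquad \alpha_n=\frac{\sigma_n}{4r},\qquad
 \Sigma_n=\{\sigma_{n+1}<|k|<\sigma_n\}\ .
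\]
Let $m_n=1$ for even $n$ and $m_n=r-2$ for odd $n$, so that
$m_n+m_{n+1}=r-1$. At step $n$ of the cascade, $m_n$ photons of frequency
$\alpha_n$ turn into $m_{n+1}$ photons of frequency $\alpha_{n+1}$ and one
escaping photon of frequency close to
\[
 \nu_n=m_n\alpha_n-m_{n+1}\alpha_{n+1}\ .
\]
Note that
\begin{equation}\label{eq:scales}
 \sigma_{n+1}<\frac{\alpha_n}{2},\qquad
 m_{n+1}\alpha_{n+1}<\frac{\alpha_n}{8},\qquad
 m_n\alpha_n<\frac{\sigma_n}{4}\ .
\end{equation}
The numbers $l\alpha_n+l'\alpha_{n+1}$, with $l,l'\geq0$ integers, are all
distinct. Let $10\,d_n$ be the smallest distance between two of them in
$[0,\sigma_n/2]$. Then $10\,d_n\leq\alpha_{n+1}$ and
$|\nu_n-\alpha_n|\geq10\,d_n$. Thus the shells
$\{||k|-\alpha_n|\leq d_n\}$ and $\{||k|-\nu_n|\leq d_n\}$ are disjoint
subsets of $\Sigma_n$.

Given functions $u_j\in L^2(\R^3)$ which vanish for $|k|<\sigma_{j+1}$, we
set
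\[
 H^n=H^{\sigma_n}(v_0+u_0+\dots+u_{n-1}),\qquad E^n=\inf\spec(H^n)\ .
\]
We couple $H^n$ to two oscillators, with annihilation operators $b$, $b'$
and occupation number basis $|l,l'\ra$, by setting
\begin{equation}\label{eq:T}
 T^n(q,q')=H^n-E^n+\alpha_nb^*b+\alpha_{n+1}b'^*b'
 +G\big(q(b+b^*)+q'(b'+b'^*)\big)\ .
\end{equation}
Finally, let $\ve_n=2^{-n}\ve/34$.

\begin{proposition}\label{prop:gap}
Suppose that Hypothesis~\ref{hyp} holds. There are
$0<\sigma_0<\min(\sigma_*,\Lambda)$ and numbers $\delta_n,c_n>0$ such that
the following holds for every $n$, whenever $\|u_j\|\leq\delta_j$ for
$j<n$, $0<q\leq\delta_n$ and $0<q'\leq\delta_{n+1}$. We write $m=m_n$ and
$m'=m_{n+1}$.

\noindent$(i)$ $E^n$ is a simple eigenvalue of $H^n$, and $H^n$ has no
other spectrum below $E^n+\sigma_n/2$. The normalized ground states
$\Omega^n\in\cH$ can be chosen successively so that
$\|\Omega^n-\Omega^{n-1}\|\leq\ve_{n-1}$ for $n\geq1$.

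\noindent$(ii)$ Let $(l,l')$ be one of $(0,0)$, $(m,0)$, $(0,m')$. The
spectrum of $T^n(q,q')$ within distance $9d_n$ of
$l\alpha_n+l'\alpha_{n+1}$ consists of one simple eigenvalue $e_{ll'}$,
with a normalized eigenvector $\psi_{ll'}$, and
\[
 |e_{ll'}-l\alpha_n-l'\alpha_{n+1}|\leq\frac{d_n}{4},\qquad
 \big\|\psi_{ll'}-\Omega^n\otimes|l,l'\ra\big\|\leq\ve_n\ .
\]
Moreover $e_{00}=\inf\spec(T^n(q,q'))$.

\noindent$(iii)$ We have
$|\la\psi_{0m'},G\psi_{m0}\ra|\geq c_n\,q^mq'^{m'}$. For $n=0$ we also
have $\la\psi_{00},G\psi_{10}\ra\neq0$.
\end{proposition}

Proposition~\ref{prop:gap} is proved in Appendix~\ref{app}. It remains
true if the $\delta_n$ are decreased, so we may assume that
\begin{equation}\label{eq:delta}
 \delta_n\sup_{\sigma_{n+1}\leq x\leq\Lambda}\rho(x)^{1/2}\leq\ve_n\ .
\end{equation}

We next describe a single step in an abstract setting. Let $\cJ=\{1\}$ or
$\cJ=\{0,1\}$. Fix $d>0$ and, for $j\in\cJ$, a number $x_j>d$ and a
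non-negative radial function $\theta_j\in\cD$ whose support $B_j$ lies in
$\{||k|-x_j|\leq d\}$. Set $\theta=\sum_{j\in\cJ}\theta_j$ and
$B=\bigcup_{j\in\cJ}B_j$.

By a \emph{system} we mean self-adjoint operators $T$ and $G$ in a Hilbert
space $\cT$, with $\|G\|\leq1$, together with normalized eigenvectors
$\psi_0,\psi_1,\psi$ of $T$. Their eigenvalues $e_0<e_1<e$ are required to
be simple, each at distance at least $4d$ from the rest of $\spec(T)$, and
to satisfy
\begin{equation}\label{eq:system}
 e_0=\inf\spec(T),\qquad e+e_0-2e_1\geq6d,\qquad
 |e-e_j-x_j|\leq\frac d2\quad(j\in\cJ)\ .
\end{equation}
We set
\[
 \mu_j=\la\psi_j,G\psi\ra,\qquad
 \Gamma_j=2\pi|\mu_j|^2\int\delta(|k|-e+e_j)\,\theta_j(k)^2\,\d k\ ,
\]
and, in $\cT\otimes\gF(L^2(B))$,
\[
 T_\lambda=T+\d\Gamma(\omega)+\lambda\,G\phi(\theta)\ .
\]
We identify $\cT$ with the sector without photons.

\begin{proposition}\label{prop:weak}
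Let $\ve'>0$ and $\Gamma_*>0$. There are $L>0$ and $\lambda_*>0$,
independent of the system, such that the following holds for
$0<\lambda\leq\lambda_*$ and $t=L\lambda^{-2}$.

\noindent$(a)$ Suppose that $\cJ=\{1\}$ and $\Gamma_1\geq\Gamma_*$. There
is a unit vector $f\in\cD$, supported in $B_1$, with
\[
 \|\e^{-itT_\lambda}\psi-a^*(f)\psi_1\|\leq\ve',\qquad
 I_+(f,\lambda\theta_1)\leq\ve'\ .
\]
For fixed $\lambda$, the $C^2$ norm of $f$ is bounded independently of the
system.

\noindent$(b)$ Suppose that $\cJ=\{0,1\}$ and $\Gamma_0=\Gamma_1=1$. There
are unit vectors $\fin,f\in\cD$, supported in $B_0$ and $B_1$
respectively, with
\[
 \|\e^{-itT_\lambda}a^*(\fin)\psi_0-a^*(f)\psi_1\|\leq\ve',\qquad
 I_-(\fin,\lambda\theta_0)+I_+(f,\lambda\theta_1)\leq\ve'\ .
\]
\end{proposition}

All the steps can be realized by one form factor. Let $\cG_0=\{1\}$, and
let $\cG_n=[1/n,1]$ for $n\geq1$.

\begin{theorem}\label{thm:step}
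Suppose that Hypothesis~\ref{hyp} holds. There are radial functions
$u_n\in\cD$, supported in $\{\sigma_{n+1}\leq|k|\leq\Lambda\}$, with
$\|u_n\|\leq\delta_n$, whose sum $u$ is smooth away from the origin and
positive for $0<|k|<\Lambda$. There are also times $t_n>0$, unit vectors
$p_n\in\cD$ supported in $\Sigma_n$, and a unit vector $\fin\in\cD$
supported in $\Sigma_0$, with the following property.

For $0<g\leq1$, let $\Omega^n$ be the ground states associated with the
sequence $(gu_j)$. Set
\begin{gather*}
 \Psi_0=a^*(\fin)\Omega^0,\qquad
 \Psi_n=(m_n!)^{-1/2}a^*(p_n)^{m_n}\Omega^n\quad(n\geq1)\ ,\\
 \Psi_n'=(m_{n+1}!)^{-1/2}a^*(p_{n+1})^{m_{n+1}}\Omega^n\quad(n\geq0)\ .
\end{gather*}
Then, for $n\geq0$ and $g\in\cG_n$, there is a unit vector $f_n\in\cD$,
supported in $\Sigma_n$, such that
\begin{equation}\label{eq:step}
 \|\e^{-it_nH_g}\Psi_n-a^*(f_n)\Psi_n'\|\leq4\ve_n,\qquad
 I_+(f_n,v_0+gu)\leq3\ve_n\ .
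\end{equation}
Moreover $I_-(\fin,v_0+u)\leq3\ve_0$.
\end{theorem}

\section{The weak coupling limit}\label{sec:weak}

We now prove Proposition~\ref{prop:weak}. We may suppose that $\ve'<1$
and, since a phase can be absorbed in $f$, that $e_0=0$. Then
$e\leq2(e-e_1)\leq2x_1+d$. In this section the constants implied by $\cO$
depend only on $d$, $x_j$, $\theta_j$ and $L$.

Let $T_{\rm f}=T+\d\Gamma(\omega)$ and $V=G\phi(\theta)$. Let $P$ be the
projection onto
\[
 \C\psi\oplus\bigoplus_{j\in\cJ}\psi_j\otimes L^2(B_j)\ .
\]
On $B_j$ we have $||k|-e+e_j|\leq3d/2$. Hence $B_0$ and $B_1$ are
disjoint, and the spectrum of $T_{\rm f}$ on $\Ran P$ lies within $3d/2$
of $e$. On the range of $P^\perp=1-P$ it lies at distance at least $5d/2$
from $e$. For states with at most one photon this follows from the
isolation of $e$ and $e_j$. For the others it follows from
$2(e-e_1-3d/2)\geq e+3d$.

We first reduce $T_\lambda$ to $\Ran P$ up to second order. For a bounded
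operator $X=P^\perp XP$ let
\begin{equation}\label{eq:L}
 \cL X=\frac1{2\pi i}\oint_{|z-e|=2d}
 (T_{\rm f}-z)^{-1}X(T_{\rm f}-z)^{-1}\,\d z\ .
\end{equation}
This is the unique bounded solution $Y=P^\perp YP$ of
$T_{\rm f}Y-YT_{\rm f}=-X$. By \eqref{eq:Nbound}, both $\cL X$ and
$V\cL X$ are $\cO(\|X\|)$. We set
\begin{gather*}
 Y_1=\cL(P^\perp VP),\qquad Y_2=\cL(P^\perp VY_1-Y_1PVP),\qquad
 M=PVY_1\ ,\\
 J_\lambda=P+\lambda Y_1+\lambda^2Y_2,\qquad
 Z_\lambda=T_{\rm f}P+\lambda PVP+\lambda^2M\ .
\end{gather*}
Comparing the powers of $\lambda$ we get
\begin{equation}\label{eq:inter}
 T_\lambda J_\lambda-J_\lambda Z_\lambda=\cO(\lambda^3)\ .
\end{equation}

For $\xi\in L^2(B_j)$ we have
\begin{equation}\label{eq:PVP}
 PV\psi=\sum_{j\in\cJ}\mu_j\,\psi_j\otimes\theta_j,\qquad
 PV(\psi_j\otimes\xi)=\overline{\mu_j}\,\la\theta_j,\xi\ra\,\psi\ .
\end{equation}
We claim that there are real numbers $s,s_j=\cO(1)$ such that
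\begin{equation}\label{eq:M}
 M\psi=s\psi,\qquad
 M(\psi_j\otimes\xi)=s_j\,\psi_j\otimes\xi+\cO(\|\xi\|_{L^1})\ .
\end{equation}
Indeed $M$ preserves the parity of the photon number. This gives the first
relation, with $s=-\la P^\perp V\psi,(T_{\rm f}-e)^{-1}P^\perp V\psi\ra$.

For the second one we split $Y_1$ according to
$V=Ga(\theta)+Ga^*(\theta)$. By \eqref{eq:L}, the annihilation part
depends on $\xi$ only through the numbers
$\la\theta,(e_j+\omega-z)^{-1}\xi\ra$, which are $\cO(\|\xi\|_{L^1})$. On
the one-photon sector $T_{\rm f}-e_j\geq4d$, so we can define
$\Xi_j=(T_{\rm f}-e_j)^{-1}(G\psi_j\otimes\theta)$. The creation part of
$Y_1$ maps $\psi_j\otimes\xi$ to $-a^*(\xi)\Xi_j$, because this map solves
the equation which characterizes it. Applying $PV$ we obtain
\[
 -\la\theta,\xi\ra\,PG\,\Xi_j
 -\la G\psi_j\otimes\theta,\Xi_j\ra\,\psi_j\otimes\xi\ .
\]
This proves \eqref{eq:M}, with $s_j=-\la G\psi_j\otimes\theta,\Xi_j\ra$.

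We now introduce the photon wave packets. Let
\[
 h_j(t)=|\mu_j|^2\int\theta_j(k)^2\,\e^{-it(|k|-e+e_j)}\,\d k\ .
\]
Then $h_j(t)=|\mu_j|^2\,\cO((1+|t|)^{-3})$ and
$h_j(-t)=\overline{h_j(t)}$. Thus, for some real $\kappa_j=\cO(1)$,
\begin{equation}\label{eq:h}
 \int_\R h_j=\Gamma_j,\qquad\int_0^\infty h_j=\frac{\Gamma_j}2+i\kappa_j\ .
\end{equation}
For a function $F$ supported in $[-L,L]$, with total variation $\cO(1)$,
we define $[F]_j\in\cD$ by
\begin{equation}\label{eq:packet}
 [F]_j(k)=\lambda\mu_j\theta_j(k)\int
 \e^{-it(|k|-e+e_j)}F(\lambda^2t)\,\d t\ .
\end{equation}
We have $[F]_j(k)=\cO\big(\lambda/(\lambda^2+||k|-e+e_j|)\big)$. We also
have
\[
 \|[F]_j\|^2=\int h_j(t)\int F(y+\lambda^2t)\overline{F(y)}\,\d y\,\d t\ .
\]
These two facts yield
\begin{equation}\label{eq:norms}
 \|[F]_j\|_{L^1}=\cO(\lambda|\log\lambda|),\qquad
 \|[F]_j\|^2=\Gamma_j\|F\|_{L^2}^2+\cO(\lambda^2)\ .
\end{equation}
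If $F$ is supported in $\{\pm y\geq0\}$, then
\begin{equation}\label{eq:outgoing}
 I_\pm([F]_j,\lambda\theta_j)\leq\frac{\lambda^2\|F\|_\infty}{|\mu_j|}
 \int_0^\infty\!\!\int_0^\infty|h_j(t+t')|\,\d t\,\d t'=\cO(\lambda^2)\ .
\end{equation}

Set $s'=s+\sum_{j\in\cJ}\kappa_j$ and $U_1=0$. Suppose that
$c\in C^1([0,L])$ and $U_0\in C_0^1((0,L))$ have $C^1$ norms $\cO(1)$ and
satisfy
\begin{equation}\label{eq:ode}
 ic'=s'c+\sum_{j\in\cJ}\Gamma_j\Big(U_j-\frac i2c\Big)\ .
\end{equation}
For $\tau=\lambda^2t\in[0,L]$ we set
\begin{gather*}
 F_j(\tau,y)=\e^{-is_jy}
 \big(U_j(\tau-y)-i\,\mathbf 1_{\{0<y<\tau\}}\,c(\tau-y)\big)\ ,\\
 \xi_j(t)=[F_j(\tau,\cdot)]_j,\qquad
 \Phi(t)=c(\tau)\psi+\sum_{j\in\cJ}\psi_j\otimes\xi_j(t)\ .
\end{gather*}
With $\varpi_j=|k|-e+e_j+\lambda^2s_j$, this means that
\[
 \xi_j(t)=\lambda\mu_j\theta_j\Big(
 \int_\R\e^{-i(t-t')\varpi_j}U_j(\lambda^2t')\,\d t'
 -i\int_0^t\e^{-i(t-t')\varpi_j}c(\lambda^2t')\,\d t'\Big)\ .
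\]
Hence $i\dot\xi_j=\varpi_j\xi_j+\lambda\mu_j\theta_j\,c(\tau)$. By
\eqref{eq:h} and the decay of $h_j$,
\begin{align*}
 \lambda\overline{\mu_j}\la\theta_j,\xi_j(t)\ra
 &=\lambda^2\int h_j(t')F_j(\tau,\lambda^2t')\,\d t'\\
 &=\lambda^2\Big(\Gamma_jU_j(\tau)
 +\big(\kappa_j-\tfrac i2\Gamma_j\big)c(\tau)
 +\cO\big(\lambda^2+(1+t)^{-2}\big)\Big)\ .
\end{align*}
Combining these relations with \eqref{eq:PVP}, \eqref{eq:M},
\eqref{eq:norms} and \eqref{eq:ode}, we get
\[
 i\dot\Phi-(Z_\lambda-e)\Phi
 =\cO\big(\lambda^3|\log\lambda|+\lambda^2(1+t)^{-2}\big)\ .
\]
We integrate the derivative of $\e^{it(T_\lambda-e)}J_\lambda\Phi(t)$, and
we use \eqref{eq:inter} and $J_\lambda=P+\cO(\lambda)$. For
$t=L\lambda^{-2}$ this yields
\begin{equation}\label{eq:duhamel}
 \|\e^{-it(T_\lambda-e)}\Phi(0)-\Phi(t)\|=\cO(\lambda|\log\lambda|)\ .
\end{equation}

In case $(a)$ we choose $L$ with $\e^{-\Gamma_*L/2}\leq\ve'/4$, and
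$c(\tau)=\e^{-(is'+\Gamma_1/2)\tau}$. Then $\Phi(0)=\psi$ and
$|c(L)|\leq\ve'/4$. For $t=L\lambda^{-2}$, \eqref{eq:norms} gives
$\|\xi_1(t)\|^2=1-|c(L)|^2+\cO(\lambda^2)$. We take
\begin{equation}\label{eq:f}
 f=\e^{-ite}\,\xi_1(t)/\|\xi_1(t)\|\ .
\end{equation}
For small $\lambda$ the two estimates follow from \eqref{eq:duhamel} and
\eqref{eq:outgoing}. The bound on the $C^2$ norm is read off from
\eqref{eq:packet}.

In case $(b)$ we choose $L$ and a real function
$\Theta\in C_0^\infty((0,L))$ with $\|\Theta\|_{L^2}=1$ and
$\|\Theta'\|_{L^2}\leq\ve'/4$. Equation \eqref{eq:ode} is satisfied by
\[
 c=\e^{-is'\tau}\Theta,\qquad U_0=i\e^{-is'\tau}(\Theta'+\Theta)\ .
\]
We have $\Phi(0)=\psi_0\otimes\xi_0(0)$. The function $F_0(0,\cdot)$ is
supported in $\{y\leq0\}$, and its squared norm is $1+\|\Theta'\|^2$. At
the final time $c(L)=0$, $\|F_0(L,\cdot)\|=\|\Theta'\|$ and
$\|F_1(L,\cdot)\|=1$. We take $\fin=\xi_0(0)/\|\xi_0(0)\|$, and $f$ as in
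\eqref{eq:f}. The estimates follow from \eqref{eq:norms},
\eqref{eq:outgoing} and \eqref{eq:duhamel}. This proves
Proposition~\ref{prop:weak}. \qed

\section{Proof of Theorem~\ref{thm:step}}\label{sec:construction}

We shall take
\begin{equation}\label{eq:un}
 u_n=q_np_n+\lambda_nw_n+\beta_n\zeta_n\ ,
\end{equation}
with positive numbers $q_n,\lambda_n,\beta_n$ and non-negative radial
functions $p_n,w_n,\zeta_n\in\cD$.

The peak $p_n$ has norm one and is supported in
$S_n=\{||k|-\alpha_n|\leq\eta_n\}$, where $\eta_n\leq d_n$ is to be
chosen. For $n\geq1$, $w_n$ is a fixed function which is positive exactly
when $||k|-\nu_n|<d_n$. The function $w_0$ is specified below. The
function $\zeta_n$ is fixed, has norm one, and is positive exactly when
$\sigma_{n+1}<|k|<\Lambda$. It only serves to make $u$ positive.

We first state the comparison which dictates the choice of the parameters.
Suppose that they have been chosen with $\|u_j\|\leq\delta_j$ for all $j$,
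and with $\supp w_n\subset\Sigma_n\setminus S_n$. Fix $n$ and $g$. Let
$\omega^\flat$ be equal to $\alpha_n$ on $S_n$, to $\alpha_{n+1}$ on
$S_{n+1}$, and to $\omega$ elsewhere. We set
\begin{align*}
 v^\flat&=v_0+g\big(u_0+\dots+u_{n-1}
 +q_np_n+q_{n+1}p_{n+1}+\lambda_nw_n\big)\ ,\\
 \gh^\flat&=L^2(\{|k|\geq\sigma_n\})\oplus\C p_n\oplus\C p_{n+1}
 \oplus L^2(\supp w_n)\ .
\end{align*}
The space $\gh^\flat$ contains $v^\flat$ and reduces $\omega^\flat$. In
$\cK\otimes\gF(\gh^\flat)$, with $b=a(p_n)$ and $b'=a(p_{n+1})$, we have
\begin{equation}\label{eq:flat}
\begin{split}
 H^\flat&:=K+\d\Gamma(\omega^\flat)+G\phi(v^\flat)\\
 &=E^n+T^n(gq_n,gq_{n+1})+\d\Gamma(\omega|_{\supp w_n})
 +\lambda_n\,gG\,\phi(w_n)\ .
\end{split}
\end{equation}
Here and below, $H^n$ is associated with the sequence $(gu_j)$.

The function $\fin$ will be supported in $\supp w_0$, so that $\Psi_n$
belongs to $\cK\otimes\gF(\gh^\flat)$ for every $n\geq0$. On this space
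$N\leq\alpha_{n+1}^{-1}\d\Gamma(\omega^\flat)$. Moreover
$\|v^\flat\|\leq\|v_0\|+1$, and $\|H^\flat\Psi_n\|$ is bounded in terms of
$n$ only. By \eqref{eq:Nbound} and the conservation of $H^\flat$, there is
a number $N_n$, independent of $g$ and of all the parameters in
\eqref{eq:un}, such that
\[
 \sup_t\|(N+1)\e^{-itH^\flat}\Psi_n\|\leq N_n\ .
\]
The Duhamel formula then gives, for $t\geq0$,
\begin{equation}\label{eq:compare}
 \|(\e^{-itH_g}-\e^{-itH^\flat})\Psi_n\|\leq
 tN_n\big(\max(\eta_n,\eta_{n+1})+2\|v_0+gu-v^\flat\|\big)\ .
\end{equation}

We now choose the parameters by induction. Let $q_0=\delta_0/3$,
$q_1=\delta_1/3$ and $\Delta_{-1}=1$. At the beginning of step $n$ we know
$u_0,\dots,u_{n-1}$, $q_n$, $q_{n+1}$ and a number $\Delta_{n-1}>0$. For
$g\in\cG_n$ consider the operators $T=T^n(gq_n,gq_{n+1})$ and $gG$, with
the eigenvectors
\[
 \psi_0=\psi_{00},\qquad\psi_1=\psi_{0m_{n+1}},\qquad\psi=\psi_{m_n0}\ .
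\]
By Proposition~\ref{prop:gap}$(ii)$ and \eqref{eq:scales}, they form a
system with $d=d_n$, $x_1=\nu_n$ and, if $n=0$, $x_0=\alpha_0$. Note that
it does not depend on $\eta_n$ or $\eta_{n+1}$.

If $n\geq1$ we take $\cJ=\{1\}$ and $\theta_1=w_n$. By
Proposition~\ref{prop:gap}$(iii)$,
\[
 |\mu_1|\geq c_n\,n^{-r}q_n^{m_n}q_{n+1}^{m_{n+1}}\qquad(g\in\cG_n)\ .
\]
Since $w_n$ is bounded from below on $\{||k|-\nu_n|\leq d_n/2\}$,
$\Gamma_1$ has a positive lower bound on $\cG_n$. Thus
Proposition~\ref{prop:weak}$(a)$ applies uniformly in $g\in\cG_n$.

If $n=0$, then $g=1$ and we take $\cJ=\{0,1\}$. Both $\mu_0$ and $\mu_1$
are non-zero. From $[b,T]=\alpha_0b+q_0G$ we get
\[
 (e-e_0-\alpha_0)\la\psi_0,b\psi\ra=q_0\mu_0\neq0\ .
\]
Hence $e-e_0\neq\alpha_0$. We can therefore choose $\theta_0$ and
$\theta_1$ so that $\Gamma_0=\Gamma_1=1$ and so that $\supp\theta_0$ does
not meet the sphere $|k|=\alpha_0$. We set $w_0=\theta_0+\theta_1$, and
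Proposition~\ref{prop:weak}$(b)$ applies.

In both cases we take $\ve'=\ve_n$, and we fix $\lambda_n\leq\lambda_*$
such that
\begin{equation}\label{eq:lambda}
 \|\lambda_nw_n\|\leq\min(\delta_n/3,\ 2^{-n}\Delta_{n-1})\ .
\end{equation}
Proposition~\ref{prop:weak} provides the time $t_n=L\lambda_n^{-2}$, the
functions $f_n$ for $g\in\cG_n$ and, if $n=0$, the function $\fin$. We
multiply $f_n$ by the phase $\e^{-it_nE^n}$. We then set
\[
 \Delta_n=\min\Big(\Delta_{n-1},\ \frac{\ve_n}{13\,t_nN_n}\Big)\ .
\]

We complete step $n$ by choosing $\eta_n$, $\beta_n$ and $q_{n+2}$ in
$(0,2^{-n}\Delta_n]$, so small that
\begin{gather}
 \eta_n\leq d_n,\qquad S_n\cap\supp w_n=\emptyset,\qquad
 q_{n+2}\leq\delta_{n+2}/3\ ,\nonumber\\
 \beta_n\leq\delta_n/3,\qquad\beta_n\|\zeta_n\|_{C^n}\leq2^{-n},\qquad
 \beta_nI_-(\fin,\zeta_n)\leq2^{-n}\ve_0\ ,\label{eq:beta1}\\
 \beta_nI_+(f_j,\zeta_n)\leq2^{-n}\ve_j\qquad
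 (j\leq n,\ g\in\cG_j)\ .\label{eq:beta2}
\end{gather}
The last condition can be met because, for each $j$, the functions $f_j$
are supported in a fixed shell and are bounded in $C^2$ uniformly in $g$.
We pick any $p_n$ as described above. This defines $u_n$, and
$\|u_n\|\leq\delta_n$.

The series $\sum\beta_n\zeta_n$ converges in every $C^l(\R^3)$. The other
terms of $u=\sum u_n$ have disjoint supports which accumulate only at the
origin. Hence $u$ is smooth away from the origin, and it is positive for
$0<|k|<\Lambda$. By \eqref{eq:delta} it satisfies \eqref{eq:weight}, so
$H_g$ is well defined.

It remains to verify the estimates. We have
\[
 \|v_0+gu-v^\flat\|\leq\sum_{j\geq n}
 \big(\beta_j+\|\lambda_{j+1}w_{j+1}\|+q_{j+2}\big)\leq6\Delta_n\ ,
\]
and $\eta_n,\eta_{n+1}\leq\Delta_n$. Thus the right hand side of
\eqref{eq:compare} is at most $\ve_n$ for $t=t_n$.

By \eqref{eq:flat}, $H^\flat-E^n$ is the operator $T_{\lambda_n}$ of
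Proposition~\ref{prop:weak}. By Proposition~\ref{prop:gap}$(ii)$, $\Psi_n$
is within $\ve_n$ of the initial vector of that proposition, and
$a^*(f_n)\Psi_n'$ is within $\ve_n$ of $a^*(f_n)\psi_1$. Adding the four
errors we get the first estimate in \eqref{eq:step}.

On the support of $f_n$, and on that of $\fin$ when $n=0$, we have
\[
 v_0+gu=g\Big(\lambda_nw_n+\sum_{j\geq n}\beta_j\zeta_j\Big)\ .
\]
The bounds on $I_+$ and $I_-$ now follow from Proposition~\ref{prop:weak},
\eqref{eq:beta1} and \eqref{eq:beta2}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Let $u$ be given by Theorem~\ref{thm:step}, and let $0<g\leq1$. We have
seen that \eqref{eq:weight} holds. By \eqref{eq:Nbound} and
\eqref{eq:delta}, the operators $H(v_0+g\sum_{j<n}u_j)$ converge to $H_g$
in the norm resolvent sense. They are uniformly bounded from below, so
$E^n\to E_g$. Their ground states $\Omega^n$ form a Cauchy sequence. Its
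limit $\Omega_g$ is a ground state of $H_g$, and
$\|\Omega_g-\Omega^0\|\leq2\ve_0$.

For a unit vector $f\in\cD$ let
\[
 R(f)=a_+^*(f)P_0(f)\ .
\]
This is a partial isometry whose range is that of $P_1(f)$. For $\Psi$ in
the domain of $a(f)$ we have
\[
 \|(a_+^*(f)-R(f))\Psi\|^2=\sum_{j\geq1}(j+1)\|P_j(f)\Psi\|^2
 \leq2\|a_+(f)\Psi\|^2\ .
\]

Let $g\in\cG_n$. The vector $\Psi_n'$ has no photon in $\Sigma_n$, so
$a(f_n)\Psi_n'=0$. By \eqref{eq:apm} and \eqref{eq:step} we get
\[
 \|(a^*(f_n)-R(f_n))\Psi_n'\|\leq3(1+\sqrt2)\ve_n\leq8\ve_n\ .
\]
Neither $\Omega^n$ nor $\Omega^{n+1}$ has a photon in $\Sigma_{n+1}$.
Hence $\|\Psi_n'-\Psi_{n+1}\|=\|\Omega^n-\Omega^{n+1}\|\leq\ve_n$, and
\begin{equation}\label{eq:recursion}
 \|\e^{-it_nH_g}\Psi_n-R(f_n)\Psi_{n+1}\|\leq13\ve_n\ .
\end{equation}

Let $l$ be such that $g\in\cG_l$. Then $g\in\cG_n$ for all $n\geq l$. Set
$\tau_n=t_l+\dots+t_n$ and $\tilde f_n=\e^{i\tau_n\omega}f_n$. The
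sequence $\mathbf f^l=(\tilde f_n)_{n\geq l}$ is orthonormal, since the
supports are disjoint. By \eqref{eq:apm},
$\e^{i\tau_nH_g}R(f_n)=R(\tilde f_n)\e^{i\tau_nH_g}$. Iterating
\eqref{eq:recursion} we obtain, for every $n\geq l$,
\[
 \big\|\Psi_l-R(\tilde f_l)\cdots R(\tilde f_n)\,
 \e^{i\tau_nH_g}\Psi_{n+1}\big\|\leq13\sum_{j=l}^n\ve_j\leq26\ve_l\ .
\]
By \eqref{eq:SvN}, the second vector lies in the range of
$P_1(\tilde f_l)\cdots P_1(\tilde f_n)$. Letting $n\to\infty$ we get
\begin{equation}\label{eq:Q}
 \|(1-Q(\mathbf f^l))\Psi_l\|\leq26\ve_l<1\ .
\end{equation}
Since $\|\Psi_l\|=1$, we have $Q(\mathbf f^l)\neq0$.
Proposition~\ref{prop:Q} now gives $\cH^+_{\rm coh}\neq\cH$. It also gives
$(ii)$, the exceptional subspace being the kernel of $Q(\mathbf f^l)$.

By \eqref{eq:Q}, the projection of $\Psi_l$ onto $\Ran W_+$ tends to zero
as $l\to\infty$. On the other hand, for $l\geq1$,
\[
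 \la\Psi_l,H_g\Psi_l\ra=E^l+m_l\la p_l,\omega p_l\ra
 +g\Big\la\Psi_l,G\phi\Big(\sum_{j\geq l}u_j\Big)\Psi_l\Big\ra\ .
\]
Since $\la\Psi_l,\d\Gamma(\omega)\Psi_l\ra$ is bounded, this tends to
$E_g$ by \eqref{eq:Nbound}. Thus the distance from $\Psi_l$ to the
spectral subspace for $[E_g,E_g+\delta]$ tends to zero. This subspace
cannot be contained in $\Ran W_+$, and $(i)$ is proved.

Finally let $g=1$ and $l=0$. We have $a_-(\fin)\Omega_1=0$ and
$a(\fin)\Omega^0=0$. By \eqref{eq:apm},
$\|a(\fin)(\Omega_1-\Omega^0)\|\leq3\ve_0$. Using
$\|a^*(\fin)\Psi\|\leq\|\Psi\|+\|a(\fin)\Psi\|$ we obtain
\[
 \|a_-^*(\fin)\Omega_1-\Psi_0\|\leq
 3\ve_0+\|a^*(\fin)(\Omega_1-\Omega^0)\|\leq8\ve_0\ .
\]
Together with \eqref{eq:Q} this yields
$\|(1-Q(\mathbf f^0))a_-^*(\fin)\Omega_1\|\leq34\ve_0=\ve$. Since
$a_-^*(\fin)\Omega_1=W_-(\Omega_1\otimes\fin)$ and
$W_+^*Q(\mathbf f^0)=0$, we get $\|S(\Omega_1\otimes\fin)\|\leq\ve$. This
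proves $(iii)$. \qed

\appendix
\section{}\label{app}

This appendix contains the proof of Proposition~\ref{prop:gap}. The point
is that, to leading order, the matrix element in $(iii)$ is a nonlinear
response function whose static value is a multiple of $\cE^{(r)}(0)$. We
use the analytic perturbation theory of simple isolated eigenvalues
\cite[chapter~VII]{Kato}.

Let $A\geq0$ be a self-adjoint operator with no spectrum in
$(0,\sigma/2)$, whose kernel is spanned by a unit vector $\Omega$. For
$|s|\leq\sigma/4$, let $\mathsf R(s)$ be equal to $(A-s)^{-1}$ on
$\Omega^\perp$ and to zero on $\C\Omega$. Fix integers $m,m'\geq0$ with
$m+m'\leq r-1$. We compute with polynomials in two real indeterminates
$z,z'$, modulo $z^{m+1}$ and $z'^{m'+1}$. The coefficient of $z^jz'^{j'}$
is denoted by the index $jj'$.

For real $x,y$ with $|x|,|y|\leq\sigma/(4r)$, we define a vector valued
polynomial $X$ recursively by
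\begin{equation}\label{eq:X}
 X_{00}=\Omega,\qquad
 X_{jj'}=\mathsf R(jx+j'y)\big[(z+z')(\la\Omega,GX\ra-G)X\big]_{jj'}\ .
\end{equation}
With $D=xz\partial_z+yz'\partial_{z'}$ and $\ell=(z+z')\la\Omega,GX\ra$,
we have
\begin{equation}\label{eq:Xeq}
 \big(A+(z+z')G-D\big)X=\ell X\ .
\end{equation}
Let $\tilde X$ be defined in the same way with $(-x,-y)$ in place of
$(x,y)$. We set
\[
 \chi_{mm'}(A;x,y)=
 \left[\frac{\la\tilde X,GX\ra}{\la\tilde X,X\ra}\right]_{mm'} .
\]
This is a universal polynomial in the expectation values in $\Omega$ of
finitely many products of $G$ and of the operators
$\mathsf R(\pm(jx+j'y))$. In particular it is continuous in $(x,y)$. It
does not change if one adds to $A$ free photons on which $G$ does not act.

Suppose that $jx+j'y\neq0$ for $(j,j')\neq(0,0)$. Then $A-jx-j'y$ is
invertible, and the equations
\begin{equation}\label{eq:Phi}
 \big(A+(z+z')G-D\big)\Phi=0,\qquad\big(A+(z+z')G+D\big)\tilde\Phi=0
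\end{equation}
have unique solutions with constant term $\Omega$. By \eqref{eq:Xeq},
$\Phi=\exp(D^{-1}\ell)X$. Likewise $\tilde\Phi$ is the product of
$\tilde X$ by a scalar polynomial. By \eqref{eq:Phi} we have
$D\la\tilde\Phi,\Phi\ra=0$, so $\la\tilde\Phi,\Phi\ra=1$. Therefore
\begin{equation}\label{eq:chi}
 \chi_{mm'}(A;x,y)=\big[\la\tilde\Phi,G\Phi\ra\big]_{mm'}\ .
\end{equation}

We now choose $\sigma_0$. Let $A_*=H^{\sigma_*}(v_0)-\cE(0)$, and let
$(m,m')$ be $(1,r-2)$ or $(r-2,1)$. For $x=y=0$, \eqref{eq:X} is the
Rayleigh--Schr\"odinger expansion of the ground state of $A_*+(z+z')G$.
The Feynman--Hellmann formula gives
\[
 \chi_{mm'}(A_*;0,0)=\big[\cE'(z+z')\big]_{mm'}
 =\frac{\cE^{(r)}(0)}{m!\,m'!}\neq0\ .
\]
We can thus find $c_*>0$, and $\sigma_0$ smaller than $\sigma_*$,
$\Lambda$ and the gap of $A_*$, such that
$|\chi_{mm'}(A_*;x,y)|\geq2c_*$ for $|x|,|y|\leq\alpha_0$ and for both
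pairs $(m,m')$.

We prove $(i)$ by induction, together with the bound
\begin{equation}\label{eq:ind}
 |\chi_{mm'}(H^n-E^n;x,y)|\geq(1+2^{-n})c_*,\qquad|x|,|y|\leq\alpha_n\ ,
\end{equation}
for both pairs. We impose $\delta_j\leq2^{-j-1}$. The form factors then
have norm at most $\|v_0\|+1$, and the constants $C_n$ below do not depend
on the functions $u_j$.

The operator $H^0$ is obtained from $H^{\sigma_*}(v_0)$ by adding free
photons of energy at least $\sigma_0$. This settles the case $n=0$. Assume
that the statements hold for $n$, and let
\[
 \tilde H=H^{\sigma_{n+1}}(v_0+u_0+\dots+u_{n-1})\ .
\]
It is obtained from $H^n$ by adding free photons in $\Sigma_n$. Hence it
has the simple ground state $\Omega^n$, a gap equal to $\sigma_{n+1}$, and
the same functions $\chi_{mm'}$ for $|x|,|y|\leq\alpha_{n+1}$. We have
$H^{n+1}=\tilde H+G\phi(u_n)$ and, by \eqref{eq:Nbound},
\[
 \|\phi(u_n)(\tilde H-E^n+1)^{-1}\|\leq C_n\delta_n\ .
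\]
For small $\delta_n$, $H^{n+1}$ therefore has a simple ground state and a
gap at least $\sigma_{n+1}/2$. Its ground state, with a suitable phase,
and its reduced resolvents $\mathsf R(s)$, $|s|\leq\sigma_{n+1}/4$, differ
from those of $\tilde H$ by at most $C_n\delta_n$ in norm. Taking
$\delta_n$ small enough we get $(i)$ and \eqref{eq:ind} for $n+1$.

We turn to $(ii)$. Let $A=H^n-E^n$. Below $\sigma_n/2$, the spectrum of
$T^n(0,0)$ consists of the simple eigenvalues $l\alpha_n+l'\alpha_{n+1}$.
They are at least $10\,d_n$ apart, and the three eigenvalues in question
lie below $\sigma_n/4$. Since $A\geq0$, the perturbation in \eqref{eq:T}
multiplied by $(T^n(0,0)+1)^{-1}$ has norm at most $C_n(|q|+|q'|)$.

Let $\hat\psi_{ll'}(q,q')$ be the image of $\Omega^n\otimes|l,l'\ra$ under
the corresponding Riesz projection of $T^n(q,q')$. This vector is
holomorphic, and bounded by $2$, in a polydisc whose radius depends only
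on $n$. After decreasing $\delta_n$ and $\delta_{n+1}$ we obtain $(ii)$,
with $\psi_{ll'}=\hat\psi_{ll'}/\|\hat\psi_{ll'}\|$.

To prove $(iii)$, consider the bounded holomorphic function
\[
 \mathcal M(q,q')=\la\hat\psi_{0m'}(\bar q,\bar q'),
 G\hat\psi_{m0}(q,q')\ra\ .
\]
Each factor $q$ or $q'$ in the Neumann series changes the corresponding
occupation number by one. Hence the coefficient of $q^jq'^{j'}$ in
$\hat\psi_{m0}$ only involves occupation numbers $(l,l')$ with
$l\geq m-j$ and $l'\leq j'$. For $j\leq m$ and $j'\leq m'$, write its
component with $(l,l')=(m-j,j')$ as
\[
 \Phi_{jj'}\otimes b^j(b'^*)^{j'}|m,0\ra\ .
\]
We project the eigenvalue equation at order $q^jq'^{j'}$ onto these
occupation numbers. The corrections to the eigenvalue do not contribute,
because the coefficients of lower order have no such component. We get
\[
 (A-j\alpha_n+j'\alpha_{n+1})\Phi_{jj'}
 =-G(\Phi_{j-1,j'}+\Phi_{j,j'-1}),\qquad\Phi_{00}=\Omega^n\ ,
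\]
where terms with a negative index are zero. This is the first equation in
\eqref{eq:Phi}, for $(x,y)=(\alpha_n,-\alpha_{n+1})$. The condition
$jx+j'y\neq0$ holds since $\gamma$ is irrational.

In the same way, the coefficient of $q^jq'^{j'}$ in $\hat\psi_{0m'}$ only
involves $l\leq j$ and $l'\geq m'-j'$. Its component with
$(l,l')=(j,m'-j')$ is
\[
 \tilde\Phi_{jj'}\otimes(b^*)^jb'^{j'}|0,m'\ra\ .
\]
The operator $G$ preserves the occupation numbers. It follows that
$\mathcal M$ is divisible by $q^mq'^{m'}$, and that only the components
displayed above contribute to the coefficient of this monomial. We have
$\la0,m'|\,b^m(b'^*)^{m'}|m,0\ra=(m!\,m'!)^{1/2}$. By \eqref{eq:chi} and
the Cauchy estimates,
\begin{equation}\label{eq:amplitude}
 \left|\frac{\mathcal M(q,q')}{q^mq'^{m'}}
 -(m!\,m'!)^{1/2}\chi_{mm'}(A;\alpha_n,-\alpha_{n+1})\right|
 \leq C_n(|q|+|q'|)\ .
\end{equation}
We decrease $\delta_n$ and $\delta_{n+1}$ once more. Combining
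\eqref{eq:amplitude} with \eqref{eq:ind}, we get the first statement of
$(iii)$.

For $n=0$, \eqref{eq:amplitude} also holds with $(m,m')=(1,0)$. By
\eqref{eq:X},
\[
 \chi_{10}(A;\alpha_0,y)=-\big\la G\Omega^0,
 \big(\mathsf R(\alpha_0)+\mathsf R(-\alpha_0)\big)G\Omega^0\big\ra\ .
\]
This number is negative unless $G\Omega^0\in\C\Omega^0$. In the latter
case $\cE$ would be affine near $0$, contrary to
Hypothesis~\ref{hyp}$(ii)$. The second statement of $(iii)$ follows for
small $\delta_0$ and $\delta_1$. Each $\delta_n$ has been decreased only
finitely many times, so Proposition~\ref{prop:gap} is proved. \qed

\end{document}
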